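\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\cv}[1]{\underline{#1}}
\def\C{{\mathbb C}}
\def\D{{\mathbb D}}
\def\R{{\mathbb R}}
\def\S{{\mathbb S}}
\def\y{{\rm y}}
\def\cqfd{\hfill$\Box$}

\begin{document}
\title{Opening nodes between unduloids: degenerate embedded CMC surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\em Abstract: by opening nodes between unduloids and spheres, we obtain properly embedded constant mean curvature surfaces of finite topology which carry a non-zero square integrable Jacobi field, and at which the moduli space is singular.}
\medskip

\section{Introduction}
In \cite{kks}, Korevaar, Kusner and Solomon proved that each end of a properly embedded surface in $\R^3$ with finite topology and constant mean curvature one (CMC-1) is asymptotic to a Delaunay unduloid or a cylinder. Such a surface is called {\em non-degenerate} if its Jacobi operator $J=\Delta+|A|^2$ has no kernel in $L^2$. In \cite{kmp}, Kusner, Mazzeo and Pollack showed that the space of these surfaces with $k$ ends is locally a real analytic variety, and that near a non-degenerate surface it is a manifold of dimension $3k$, before dividing by rigid motions. This left open whether degenerate surfaces exist, and whether the moduli space has any singular point.
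\medskip

The known results point towards non-degeneracy. It was established for the surfaces with small necks constructed by Mazzeo and Pacard in \cite{mp}, and for connected sums constructed by Mazzeo, Pacard and Pollack in \cite{mpp}. In \cite{kkr}, Korevaar, Kusner and Ratzkin bounded the dimension of the $L^2$ kernel for coplanar surfaces of genus zero. In \cite{gkkrs}, together with Gro\ss e-Brauckmann and Sullivan, they proved that all these surfaces are non-degenerate. Bifurcations were found by Mazzeo and Pacard \cite{nodoids} in the family of nodoids, but nodoids are not embedded and the Jacobi fields involved are periodic. To our knowledge, no degenerate embedded, or even Alexandrov-embedded, example of finite topology was known.
\medskip

In this paper we answer both questions: there are degenerate embedded surfaces, and the moduli space is not smooth. The simplest of our examples have genus $5$ and $8$ ends.
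\medskip

In \cite{traizet}, Traizet gave a new construction of some of the surfaces of Kapouleas \cite{kapouleas}. He regards a configuration of tangent spheres as a Riemann surface with nodes, opens the nodes, and renormalizes the equations so that they extend to the surface with nodes, with an error of order $t\log t$. The gluing problem is then an ordinary application of the Implicit Function Theorem. (For minimal surfaces, opening nodes goes back to \cite{nosym}.) This is the idea we use. It suits our purpose because the surfaces come out as differentiable functions of all parameters, uniformly in the size of the necks, so a bifurcation of the limit configuration survives the gluing.
\medskip

Our configurations are not planar and contain unduloids with large necks, so we do not use the loop groups of \cite{traizet}. We open nodes directly in the equation $\Delta f=2f_s\times f_\theta$. Away from the nodes we use the linear theory of \cite{kmp} and, as in \cite{kapouleas}, solve the equation modulo its cokernel. Joining tangent CMC surfaces by small necks is not new \cite{kapouleas,mpp}. What is new is a configuration with a symmetry-breaking bifurcation, in the sense of Crandall and Rabinowitz \cite{cr}, which to first order does not move the ends.

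\section{Main result}
\label{section:main}
Fix an integer $n\geq 4$ and let $\cv{r}=3/7$. Consider a regular $n$-gon in the plane $x_3=0$, centered at the origin, with sides of length $\cv{a}=6+2\cv{r}$. Its vertices are denoted $o_0,\dots,o_{n-1}$, with $o_0$ on the positive $x_1$-axis.
\begin{definition}
The singular surface $M_0$ is the union of the following pieces.
\begin{itemize}
\item For each vertex $o_j$, the CMC-1 unduloid $U_j$ with neck radius $\cv{r}$, whose axis is the vertical line through $o_j$ and which has a bulge at height $0$. Let $\pm\ell$ be the heights of the two necks next to this bulge.
\item For each side of the polygon and each of the heights $\pm\ell$, a straight horizontal chain of three unit spheres, joining the necks of the two unduloids at the endpoints of this side.
\end{itemize}
The $8n$ points where two consecutive pieces are tangent are called nodes.
\end{definition}
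Let $G_0$ be the group generated by the rotation of angle $2\pi/n$ about the $x_3$-axis and the reflection in the plane $x_3=0$. Let $\sigma$ be the reflection in the plane $x_2=0$, and $G$ the group generated by $G_0$ and $\sigma$. Then $G$ preserves $M_0$ and acts freely on the nodes.
\begin{theorem}
\label{theorem:main}
For each small enough $t>0$, there is a $C^1$ family $(M_{t,x})_{|x|<\epsilon(t)}$ of properly embedded CMC-1 surfaces such that:
\begin{enumerate}
\item $M_{t,x}$ has genus $n+1$ and $2n$ ends, and $M_{t,0}$ converges to $M_0$ on compact sets as $t\to0$.
\item $M_{t,x}$ is invariant by $G_0$, and $\sigma(M_{t,x})=M_{t,-x}$.
\item For $x\neq0$, the surfaces $M_{t,x}$ and $M_{t,-x}$ are distinct but their ends are asymptotic to the same unduloids.
\item The normal component of $\frac{\partial}{\partial x}M_{t,x}$ at $x=0$ is a non-zero Jacobi field which decays exponentially. So $M_{t,0}$ is degenerate.
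\item Near $M_{t,0}$, the moduli space $\mathcal M$ defined in Section \ref{section:moduli} is not a $C^1$ submanifold.
\end{enumerate}
\end{theorem}

\section{Background}
\subsection{Unduloids}
We identify $\R^3$ with $\C\times\R$. For $0<r<1/2$, the unduloid with neck radius $r$ is the surface of revolution whose radius $R=R_r(x_3)$ oscillates between $r$ and $1-r$ and satisfies, with $R'=\tan\varphi$,
\begin{equation}
\label{eq:profile}
(\sin\varphi)'=\frac{\cos\varphi}{R}-2,\qquad R\cos\varphi-R^2=r(1-r).
\end{equation}
We take $R_r(0)=1-r$. The period $2\ell_r$ is the perimeter of an ellipse with major axis $1$, so $\ell_r>1$. At a neck, the principal curvatures for the inner normal $N_r$ are $1/r$ in the horizontal direction and $2-1/r$ in the vertical direction. We use the parametrization
$$X_r(s,\theta)=\big(R_r(\ell_rs)e^{i\theta},\,\ell_rs\big),$$
whose period in $s$ is independent of $r$.
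\begin{lemma}
\label{lemma:configuration}
The pieces of $M_0$ meet only at the nodes. At each node, the sum of the second fundamental forms of the two pieces, for their inner normals, is positive definite.
\end{lemma}
Proof: the eigenvalues of this sum are $(2,2)$ for two spheres, and $(10/3,2/3)$ for a sphere and an unduloid. By \eqref{eq:profile} we have $(\sin\varphi)'\leq1/3$, so a unit circle which is externally tangent to the profile at a neck has no other point in common with it. Hence the first sphere of a chain meets its unduloid only at the node. The centers of two spheres above adjacent sides are at distance at least $\sqrt2\,(1+\cv r)=10\sqrt2/7>2$, because $n\geq4$. The two layers of spheres are disjoint because $\ell>1$. For the remaining pairs, observe that the unduloids have radius at most $4/7$, and that a side of the polygon is at distance at least $\cv a$ from the sides and vertices which it does not meet.\cqfd

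\subsection{The Jacobi operator of an unduloid}
Let $C^{k,1/2}_\delta$ be the space of functions $u(s,\theta)$, even in $s$, such that $\cosh(\delta s)u$ has finite $C^{k,1/2}$ norm. Let $\mathfrak k$ be the space of Killing fields spanned by the vertical translation and the rotations about the $x_1$ and $x_2$-axes. Fix a smooth function $\eta(s)$ equal to $0$ for $s\leq2$ and to $1$ for $s\geq3$. For $K\in\mathfrak k$, let $\widehat K$ be the even function equal to $\eta\langle K,N_r\rangle$ for $s\geq0$. The following is a special case of the linear theory of \cite{kmp}.
\begin{lemma}
\label{lemma:jacobi}
For $\delta>0$ small, $(u,K)\mapsto J(u+\widehat K)$ is an isomorphism from $C^{k+2,1/2}_\delta\times\mathfrak k$ to $C^{k,1/2}_\delta$.
\end{lemma}
Proof: in conformal cylindrical coordinates, $R^2J$ is the flat Laplacian plus the periodic potential $2R^2+2r^2(1-r)^2R^{-2}$, which is less than $2$. On the Fourier modes $e^{ij\theta}$ with $|j|\geq2$, the operator $-R^2J$ is therefore coercive. Its inverse has an exponentially decaying kernel, and Schauder estimates give an isomorphism on these modes.

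On each mode with $|j|\leq1$ we have a second order ODE with periodic coefficients. A translation provides a periodic homogeneous solution. Hence all homogeneous solutions grow at most linearly, and only the zero solution decays. So for a right-hand side which is $O(e^{-\delta s})$, there is exactly one solution on $s\geq0$ which is $O(e^{-\delta s})$. It extends to an even solution if its derivative vanishes at $s=0$. The functions $\langle K,N_r\rangle$ provide one non-zero odd homogeneous solution in each of the three modes, so there is exactly one $K\in\mathfrak k$ whose addition achieves this.\cqfd

\subsection{Flux and torque}
Let $f$ be an immersion of an oriented surface, with normal $N$ and mean curvature $H$. In conformal coordinates $\Delta f=2Hf_s\times f_\theta$, which gives
\begin{equation}
\label{eq:flux}
d(*df-f\times df)=2(H-1)N\,dA.
\end{equation}
The integral of $*df-f\times df$ on a closed curve is called the flux. It is invariant by translation of $f$. If $H=1$, the form $f\times *df+|f|^2df$ is also closed, and its integral is called the torque. Consider an end which converges exponentially to an unduloid of neck radius $r$, whose axis goes through a point $o$ and has unit direction $d$, pointing to infinity. The flux and torque leaving through this end are \cite{kks}
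\begin{equation}
\label{eq:ends}
2\pi r(1-r)\,d\quad\mbox{ and }\quad 2\pi r(1-r)\,o\times d.
\end{equation}

\subsection{The moduli space}
\label{section:moduli}
We recall the results of \cite{kmp}, which are only needed for Point (5). Let $M$ be a properly embedded CMC-1 surface with finite topology and $k$ ends. Nearby surfaces are obtained by first changing the asymptotic unduloids, which takes a $6k$-dimensional space $W$ of parameters, and then taking the normal graph of a function in a space $\mathcal B$ with a small exponential weight. The mean curvature is a real analytic map on a neighborhood of $0$ in $W\times\mathcal B$, and $\mathcal M$ is the subset where it is equal to one. (We do not divide by rigid motions.)

At a point of $\mathcal M$, the differential of this map is given by the Jacobi operator and is Fredholm. The $L^2$ Jacobi fields decay exponentially and are dual to its cokernel. The quotient of its kernel by the $L^2$ Jacobi fields is a Lagrangian subspace of $W$, for the symplectic form defined by Green's formula.

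\subsection{Regular families}
\begin{definition}
Let $(E_t)_{0\leq t<t_0}$ be maps from a ball in a Banach space to a Banach space. We call the family regular if the maps $E_t$ are uniformly bounded in $C^4$ and $\sup\|E_t-E_0\|=O(t|\log t|)$.
\end{definition}
By interpolation, $E_t$ then converges to $E_0$ in $C^3$ on smaller balls. Compositions of regular families are regular. We use the Implicit Function Theorem in the following form. Assume that $E_t(\y,Z)$ is regular, that $E_0(\cv\y,\cv Z)=0$ and that $T=d_ZE_0(\cv\y,\cv Z)$ is invertible. Then for small $t$ and for $\y$ in a fixed neighborhood of $\cv\y$, the equation $E_t=0$ has a unique solution $Z_t(\y)$ near $\cv Z$, and the family $Z_t$ is regular. Indeed, $Z\mapsto Z-T^{-1}E_t(\y,Z)$ is a contraction, uniformly in $t$ and $\y$.

\section{Strategy}
A chain of spheres joined by small necks behaves like a string under tension whose endpoints can slide on the unduloids. It is balanced when it is straight and orthogonal to both of them. The radius of curvature of the profile at a neck is $r/(1-2r)$, which is equal to $3$ when $r=3/7$. For this value, the two centers of curvature are at the middle of the chain. To first order, the chain can then tilt about its middle in a vertical plane and remain balanced.

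We tilt all upper chains in the same way around the polygon, and the lower chains symmetrically. This keeps the symmetries in $G_0$ and breaks $\sigma$. For small $t$ we find a branch of CMC-1 surfaces parametrized by the tilt $x$. The symmetry $G_0$ forces all ends to have the same torque about the $x_3$-axis, so this torque is zero. As a consequence, the asymptotic unduloids keep the symmetry $\sigma$ which the surface has lost. They are even functions of $x$, and the derivative at $x=0$ decays.

\section{Opening nodes}
This section is local. We write $(\zeta,x_3)$ for the points of $\C\times\R$ and $\D_\rho$ for the disk $|\zeta|<\rho$. Let $H^+(u)$ and $H^-(u)$ be the mean curvatures of the graph of $u$ for the upward and downward normals. Consider two smooth functions $\cv u^\pm$ near $0$ such that
$$H^\pm(\cv u^\pm)=1,\qquad\cv u^\pm(0)=0,\qquad\nabla\cv u^\pm(0)=0,\qquad\nabla^2(\cv u^+-\cv u^-)(0)>0.$$
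For $t\geq0$ let
$$A_t=\{(z,w)\in\C^2:\ |z|\leq1,\ |w|\leq1,\ zw=t^2\}.$$
So $A_0$ is a pair of disks joined at a node. For $t>0$ we put $L=-\log t$ and identify $A_t$ with $[-L,L]\times\S^1$ by $z=te^{s+i\theta}$, $w=te^{-s-i\theta}$.
\begin{proposition}
\label{proposition:node}
If $\rho>0$ is small enough, there is a neighborhood $\mathcal O$ of $(\cv u^+,\cv u^-,1)$ in $C^{10}(\overline\D_{2\rho})^2\times\R$ with the following property. To each small $t\geq0$ and each $(u^+,u^-,\tau)\in\mathcal O$, one can associate a number $g_t$ and a conformal CMC-1 immersion $f_t$ of $A_t$ in the ball $B(0,2\rho)$, such that:
\begin{enumerate}
\item The images of $\{|z|\geq1/4\}$ and $\{|w|\geq1/4\}$ are graphs of functions $v_t^+$ and $v_t^-$ over annuli, with $H^\pm(v_t^\pm)=1$. The outer boundaries $\gamma^\pm$ of these annuli enclose $\D_{2\rho/3}$, and
$$v_t^+=u^+-g_t\ \mbox{ on }\gamma^+,\qquad v_t^-=u^-\ \mbox{ on }\gamma^-.$$
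The image of $\{|z|\leq1/4,\,|w|\leq1/4\}$ projects in $\D_{\rho/3}$.
\item At $t=0$, the images of the two whole disks are graphs, still denoted $v_0^\pm$, which are tangent at the node. Let $\nu$ be their common normal, scaled so that $\nu_3=1$.
\item For $t>0$, let $t\Phi_t$ be the flux of the circle $s=0$, and put $\Phi_0=4\pi\rho\tau\nu$. Then $g_t$, $\Phi_t$ and the restrictions of $v_t^\pm$ to $\rho/3\leq|\zeta|\leq\rho/2$, in any $C^k$ norm, are regular families of functions of $(u^+,u^-,\tau)$.
\item For $t>0$, $f_t$ is an embedding.
\end{enumerate}
\end{proposition}
The graphs of $u^\pm$ are not assumed to be CMC. If they are CMC-1, the maximum principle gives $v_0^+=u^+-g_0$ and $v_0^-=u^-$. In this case $g_0$ is the minimum of $u^+-u^-$, and $\nu$ is normal to both graphs at the point where it is attained.
\medskip

The rest of this section is the proof of Proposition \ref{proposition:node}. We rescale by $1/\rho$ and keep the same names, so $u^\pm$ are defined on $\overline\D_2$ and the equation is
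\begin{equation}
\label{eq:H}
\Delta f=2\rho\,f_s\times f_\theta.
\end{equation}

\subsection{Parameters}
Theorem \ref{theorem:neck} in the appendix gives a solution $f$ of \eqref{eq:H} on $A_t$ for each vector $b\in\R^3$ and each pair $\phi^\pm\in H^3(\S^1,\R^3)$ with mean zero, in a given ball. At $t=0$, it is a pair of solutions $f^+(z)$, $f^-(w)$ on the unit disk which vanish at $0$.

Using isothermal coordinates, choose conformal parametrizations $\cv f^\pm$ of the graphs of $\cv u^\pm$ which vanish at $0$, whose linear parts are $(z,0)$ and $(\overline w,0)$, and which converge smoothly to these linear maps as $\rho\to0$. They solve \eqref{eq:H}, so they correspond to some data $\cv\phi^\pm$. We take
$$\phi^+=\cv\phi^++\big(\kappa z+\overline{P^+(z)},\,V^+\big),\qquad\phi^-=\cv\phi^-+\big(P^-(w),\,V^-\big),\qquad b=(b^h,2\tau).$$
Here $\kappa,b^h\in\C$, the functions $V^\pm\in H^3(\S^1,\R)$ have mean zero, and $P^\pm$ are holomorphic in the disk, vanish at $0$ and have boundary values in $H^3$. The immersion will be $q+f$, with $q=(q^h,q_3)\in\C\times\R$. The unknowns are
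$$P^\pm,\ V^\pm,\ \kappa,\ b^h,\ q,\ g$$
and their central value is $0$.

\subsection{Equations}
A dot denotes the complex bilinear product on $\C^3$. By \eqref{eq:H}, the function $\Psi=(f_s-if_\theta)\cdot(f_s-if_\theta)$ is holomorphic, and $f$ is conformal when $\Psi=0$. Expand
$$\Psi=\Psi_0+\sum_{k\geq1}\big(\Psi_k^+z^k+\Psi_k^-w^k\big).$$
Writing $f=(f^h,f_3)$, we want to solve the following system:
\begin{gather}
\label{eq:conformal1}
\sum_{k\geq2}\Psi_k^+z^k=0\ \mbox{ on }|z|=1,\qquad\sum_{k\geq2}\Psi_k^-w^k=0\ \mbox{ on }|w|=1,\\
\label{eq:conformal2}
t^{-2}\Psi_0=0,\qquad t^{-1}\Psi_1^+=0,\qquad t^{-1}\Psi_1^-=0,\\
\label{eq:boundary}
\left\{\begin{array}{ll}
q_3+f_3-u^+(q^h+f^h)+g=0&\mbox{ on }|z|=1,\\
q_3+f_3-u^-(q^h+f^h)=0&\mbox{ on }|w|=1.
\end{array}\right.
\end{gather}
The left sides of \eqref{eq:conformal1} are Fourier projections of the boundary values of $\Psi$, and are viewed in $H^2$. Those of \eqref{eq:boundary} are viewed in $H^3$. Both make sense at $t=0$. In this case $\Psi=4z^2f^+_z\cdot f^+_z$ on the first disk, and likewise on the second, so \eqref{eq:conformal1} says that $f^\pm$ are conformal.

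The left sides of \eqref{eq:conformal2} are the Fourier coefficients of order $0$, $1$, $-1$ of $t^{-2}\Psi$ on the circle $s=0$. Let $\alpha=f^+_z(0)$ and $\beta=f^-_w(0)$. By Point (3) of Theorem \ref{theorem:neck}, we have on this circle
$$t^{-1}(f_s-if_\theta)=b+2\alpha e^{i\theta}-2\beta e^{-i\theta}+O(t|\log t|).$$
So we extend \eqref{eq:conformal2} at $t=0$ by
\begin{equation}
\label{eq:conformal0}
b\cdot b-8\,\alpha\cdot\beta=0,\qquad4\,b\cdot\alpha=0,\qquad-4\,b\cdot\beta=0.
\end{equation}
(Relations of this kind appear as necessary conditions in the neck analysis of harmonic maps by Yin \cite{yin}.) By Theorem \ref{theorem:neck}, the whole system is now a regular family. At $t=0$ and the central value, we have $\alpha=\frac12(1,-i,0)$, $\beta=\frac12(1,i,0)$ and $b=(0,0,2)$, and all equations are satisfied.

\subsection{Solving the equations}
We claim that for small $\rho>0$, the differential of the system with respect to the unknowns is invertible at $t=0$ and the central value.

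Leave aside the unknown $q^h$ and the last equation of \eqref{eq:conformal0}. The differential of the remaining system is continuous in $\rho$. At $\rho=0$, the maps $f^\pm$ are the harmonic extensions of $\phi^\pm$, and $\cv u^\pm=0$. The differential is then triangular:
\begin{itemize}
\item The linearization of \eqref{eq:conformal1} is $\big(4z^2(P^+)',\,4w^2(P^-)'\big)$, an isomorphism in $P^\pm$.
\item The linearization of \eqref{eq:boundary} is $(q_3+V^++g,\ q_3+V^-)$, an isomorphism in $(V^\pm,q_3,g)$.
\item When $P^\pm=V^\pm=0$, the linearization of the first two equations of \eqref{eq:conformal0} is $(-4\kappa,\,2\overline{b^h})$.
\end{itemize}
So it is invertible for small $\rho$. Fix such a $\rho>0$.

Keep $t=0$, $u^\pm=\cv u^\pm$ and $\tau=1$, and solve this partial system as a function of $q^h$. The maps $q+f^\pm$ are conformal and solve \eqref{eq:H}, so their images are graphs of mean curvature $\rho$. By \eqref{eq:boundary} and the maximum principle, they lie on the graphs of $\cv u^+-g$ and $\cv u^-$. The equation $b\cdot\alpha=0$ then gives $b=2(-\nabla\cv u^+(q^h),1)$, and $\beta$ is tangent to the graph of $\cv u^-$ above $q^h$. Hence
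$$b\cdot\beta=2\,(\beta_1,\beta_2)\cdot\nabla(\cv u^--\cv u^+)(q^h).$$
At $q^h=0$ we have $(\beta_1,\beta_2)=\frac12(1,i)$, the gradient vanishes and the Hessian is non-degenerate. So the differential of $q^h\mapsto b\cdot\beta$ is an isomorphism from $\R^2$ to $\C$. This proves the claim.

The Implicit Function Theorem now determines all unknowns as a regular family of functions of $(u^+,u^-,\tau)$. For $t>0$ we have $\Psi=0$, so $f$ is conformal. Given $\varepsilon_0>0$, if $\rho$, then $\mathcal O$ and $t$ are small enough, we have in the norm of the appendix
\begin{equation}
\label{eq:catenoid}
\|f-(z+\overline w,\,2ts)\|\leq\varepsilon_0,\qquad\mbox{where }\ z+\overline w=2t\cosh s\;e^{i\theta}.
\end{equation}
So $f$ is an immersion. Points (1) and (2) follow from \eqref{eq:catenoid}, its counterpart at $t=0$, and the equations. The mean of $f_s$ on the circle $s=0$ is $tb$, and $f\times f_\theta=O(t^2)$ there, with the same bound for its derivatives with respect to the parameters. In the original scale this gives $\Phi_t=2\pi\rho\,b+O(t)$. At $t=0$ we have $b=2\tau\nu$. Point (3) follows, using Point (4) of Theorem \ref{theorem:neck} for $v_t^\pm$.

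\subsection{The neck is embedded}
Assume that $f(s,\theta)=f(s',\theta')$ for two distinct points. By \eqref{eq:catenoid}, $|f^h|=2t\cosh s\,(1+O(\varepsilon_0))$, so $|s|$ and $|s'|$ differ by at most $1$. Let $b$, $q$, $f^\pm$ now denote the solution at $t=0$ for the same $(u^+,u^-,\tau)$. Since the unknowns form a regular family, Theorem \ref{theorem:neck} gives
\begin{equation}
\label{eq:expansion}
\|f-(tbs+f^++f^-)\|\leq Ct|\log t|.
\end{equation}
Let $s_0\geq1$ be a constant, to be chosen in the third case below.
\begin{itemize}
\item Assume that $|s|,|s'|\leq s_0+1$. On this region $t^{-1}f$ converges in $C^1$ to
$$bs+df^+(0)e^{s+i\theta}+df^-(0)e^{-s-i\theta}.$$
By \eqref{eq:conformal0}, in a suitable orthonormal frame this map is $\big((c_+e^s+c_-e^{-s})e^{i\theta},|b|s\big)$ with $4c_+\overline{c_-}=|b|^2$. It is an embedded catenoid, so this case is excluded for small $t$.
\item Assume that $s,s'\geq1$. On this region, the differential of $f^h$ as a function of $z$ is within $e^{-2}+C\varepsilon_0<2/\pi$ of the identity. Two points of a round annulus are joined in it by a path of length at most $\pi/2$ times their distance, so $f^h$ is injective. The case $s,s'\leq-1$ is excluded in the same way.
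\item Assume that $s\geq s_0$ and $s'\leq-s_0$. Outside the cylinder $|\zeta|\leq1/2$, the two halves of the neck are close to the graphs of $\cv u^+$ and $\cv u^-$, which are disjoint there. Inside, consider the function $\Theta=x_3-\frac12(v_0^++v_0^-)(\zeta)$. The graphs of $v_0^\pm$ are tangent at $q$ and $C^2$-close to those of $\cv u^\pm$ on $\D_{3/4}$, so $\Theta(q+f^+(z))\geq c|z|^2$ with $c>0$. Moreover $d\Theta(b)\geq1$. By \eqref{eq:expansion},
$$\Theta(q+f(s,\theta))\geq c|z|^2+ts-Cte^{-s}-Ct|\log t|\,|z|\geq t\big(s-Ce^{-s}-C't\log^2t\big).$$
This is positive if $s_0$ is large and $t$ is small. Likewise $\Theta(q+f(s',\theta'))<0$, a contradiction.
\end{itemize}
Up to exchanging the two points, these are all the cases. Proposition \ref{proposition:node} is proved.\cqfd

\section{The Mean Curvature Problem}
\subsection{Parameters}
For one node in each $G$-orbit, choose euclidean coordinates centered at the node in which the tangent plane is horizontal, and transport them to the other nodes by $G$. By Lemma \ref{lemma:configuration}, Proposition \ref{proposition:node} applies at each node. We use the same $\rho$ for all nodes, small enough for the balls of radius $3\rho$ about the nodes to be disjoint, and for each to meet $M_0$ in two graphs. On each sphere $S$, choose a smooth function $\chi_S\geq0$, not identically zero and supported outside these balls. We make this choice $G$-invariant. The parameters are the following.
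$$\begin{array}{|c|l|c|}
\hline
\mbox{\small parameter}&\mbox{\small meaning}&\mbox{\small central value}\\
\hline
r&\mbox{\small neck radius of the unduloids}&3/7\\
a&\mbox{\small side of the polygon}&48/7\\
c_S\in\R^3&\mbox{\small center of the sphere $S$}&\mbox{\small as in }M_0\\
\tau_p\in\R&\mbox{\small weight of the node $p$}&1\\
\hline
u\in C^{20,1/2}_\delta&\mbox{\small normal graph over the unduloids}&0\\
K\in\mathfrak k&\mbox{\small motion of the ends}&0\\
u_S\in C^{20,1/2}(\S^2)&\mbox{\small normal graph over $S$}&0\\
\mu_S\in\R^3&\mbox{\small multiplier}&0\\
\hline
\end{array}$$
The first four are denoted $\y$ and the last four $Z$. Each $u_S$ is orthogonal to the linear functions, and all data are taken to be $G_0$-invariant. The upper half $s\geq0$ of the first unduloid is immersed by
$$o_0+\exp(\eta(s)K)\big(X_r+uN_r\big),$$
where $o_0$ depends on $a$. The other halves of unduloids are its images by $G_0$. The sphere $S$ is immersed by $\omega\mapsto c_S+(1-u_S(\omega))\,\omega$ for $\omega\in\S^2$. Let $H$ be the mean curvature of these immersions. Then $H-1$ is a smooth function of $(\y,Z)$ with values in the spaces $C^{18,1/2}_\delta$ and $C^{18,1/2}(\S^2)$. Indeed, for $s\geq3$ the motion $\exp(K)$ is rigid and the coefficients are periodic.

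\subsection{The equation}
Near a node $p$, the two immersed pieces are graphs of functions $u_p^\pm$ on $\overline\D_{2\rho}$. These are $C^4$ functions of $(\y,Z)$ with values in $C^{10}$, with bounded derivatives. Apply Proposition \ref{proposition:node} to $(u_p^+,u_p^-,\tau_p)$. Fix a smooth function $\chi(\zeta)$, equal to $0$ near $|\zeta|\leq\rho/3$ and to $1$ near $|\zeta|\geq\rho/2$, and define inside $\gamma^\pm$
$$\widehat v^\pm=\chi v_t^\pm+(1-\chi)v_0^\pm.$$
The function $H^\pm(\widehat v^\pm)-1$ is smooth and supported in $\rho/3<|\zeta|<\rho/2$. We pull it back to the graph of $u_p^\pm$ by the projection on the $\zeta$-plane, and extend it by zero. Let $\mathcal S_t(\y,Z)$ be the sum of these functions over all nodes and both signs. This is a regular family and $\mathcal S_0=0$. The Mean Curvature Problem is
\begin{equation}
\label{eq:MC}
H-1=\mathcal S_t+\sum_S\chi_S\langle\mu_S,\omega\rangle.
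\end{equation}
\begin{proposition}
\label{proposition:MC}
For small $t$ and $\y$ near its central value, \eqref{eq:MC} has a unique small solution $Z_t(\y)$. The family $Z_t$ is regular and $\sigma$-equivariant, and $Z_0=0$.
\end{proposition}
Proof: at $t=0$, $Z=0$ is a solution for all $\y$. The differential with respect to $Z$ is an isomorphism on the unduloids by Lemma \ref{lemma:jacobi}. On a sphere it is
$$(u_S,\mu_S)\mapsto\tfrac12(\Delta+2)u_S-\chi_S\langle\mu_S,\omega\rangle,$$
which is an isomorphism because the matrix $\int\chi_S\,\omega\otimes\omega$ is positive definite. We apply the Implicit Function Theorem. All our choices were $G$-invariant, so equivariance follows from uniqueness.\cqfd
\medskip

From now on $Z=Z_t(\y)$. For each node $p$, let $g_p$ be the number $g_t$ given by Proposition \ref{proposition:node}. For each sphere $S$, let $F_S$ be the sum, over its two nodes, of $\Phi_t$ if $S$ is the lower graph and $-\Phi_t$ if it is the upper graph. So $tF_S$ is the total flux leaving $S$. Both $g_p$ and $F_S$ are regular families of functions of $\y$.
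\begin{proposition}
\label{proposition:glue}
Assume that $t>0$ and that all $g_p$ and $F_S$ vanish. At each node, remove the parts of the graphs of $u_p^\pm$ inside $\gamma^\pm$ and insert the neck $f_t(A_t)$. The result is a smooth immersed CMC-1 surface.
\end{proposition}
Proof: by \eqref{eq:MC}, $H^\pm(u_p^\pm)=H^\pm(\widehat v^\pm)$ inside $\gamma^\pm$, as functions of $\zeta$. Since $g_p=0$, the functions $u_p^\pm$ and $\widehat v^\pm$ agree on $\gamma^\pm$. By the maximum principle they agree inside. So $u_p^\pm=v_t^\pm$ between the circle $|\zeta|=\rho/2$ and $\gamma^\pm$, and the surface is smooth. The support of $\mathcal S_t$ has been removed, so the mean curvature is $1+\sum\chi_S\langle\mu_S,\omega\rangle$. By \eqref{eq:flux},
$$0=tF_S=2\int\chi_S\langle\mu_S,\omega\rangle N\,dA.$$
Since $N$ is close to $-\omega$, this implies $\mu_S=0$.\cqfd

\section{The Balancing Problem}
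\label{section:balancing}
It remains to solve $g_p=0$ and $F_S=0$. By $G_0$-invariance, it is enough to consider the upper chain from $U_0$ to $U_1$. Number its spheres $1,2,3$ and its nodes $0,1,2,3$ in this order. Let $e$ be the unit vector from $o_0$ to $o_1$. Superscripts denote components in the basis $(e,\,e_3\times e,\,e_3)$. We write
$$c_j=\tfrac12(o_0+o_1)+\ell_re_3+(2j-4)e+\xi_j\qquad(j=1,2,3)$$
and we single out two parameters and one equation:
$$\tau=\tfrac14(\tau_0+\tau_1+\tau_2+\tau_3),\qquad x=\tfrac12(\xi_1^3-\xi_3^3),\qquad B=\frac{F_3^3-F_1^3}{8\pi\rho}.$$
The remaining twelve parameters, other than $r$, and the remaining twelve equations are
$$\y'=\big(a,\ \tau_j-\tau_{j-1},\ \xi_j^1,\ \xi_j^2,\ \xi_2^3,\ \xi_1^3+\xi_3^3\big),\qquad\mathcal E=\big(g_0,\dots,g_3,\ F_j^1,\ F_j^2,\ F_2^3,\ F_1^3+F_3^3\big).$$

\subsection{The equations at $t=0$}
At $t=0$ the pieces are exact unduloids and spheres, so $g_j$ is the gap between two consecutive pieces in the direction $e$, and
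$$F_j=4\pi\rho\,(\tau_j\nu_j-\tau_{j-1}\nu_{j-1}).$$
Here $\nu_j$ is the normal at the point of least gap, scaled so that $\nu_j^1=1$. For each $r$ near $3/7$, all equations are satisfied by $a=6+2r$, $\xi_j=0$ and $\tau_j=1$.
\begin{proposition}
\label{proposition:linear}
At $t=0$ and at this solution, $d_{\y'}\mathcal E$ is invertible, $\partial_x\mathcal E=0$, $d_{\y'}B=0$ and
$$\partial_xB=\frac{7r-3}{6r-2}.$$
\end{proposition}
Proof: the differentials of the four gaps are
$$d\xi_1^1+\tfrac12da,\qquad d\xi_2^1-d\xi_1^1,\qquad d\xi_3^1-d\xi_2^1,\qquad\tfrac12da-d\xi_3^1,$$
which is an isomorphism in $(a,\xi_j^1)$. We also have $F_j^1=4\pi\rho(\tau_j-\tau_{j-1})$.

To differentiate the normals, consider the graphs of $\kappa^+\lambda^2/2$ and $-\kappa^-\lambda^2/2$ over a common principal direction. If the first is translated by $\varepsilon$ in this direction, the point of least gap moves to $\lambda=\kappa^+\varepsilon/(\kappa^++\kappa^-)$, and the normal there tilts by
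$$\frac{\kappa^+\kappa^-}{\kappa^++\kappa^-}\,\varepsilon.$$
For two unit spheres, this coefficient is $1/2$. For a sphere and an unduloid, it is
$$m_2=\frac1{1+r}\ \mbox{ horizontally},\qquad m_3=\frac{2r-1}{3r-1}\ \mbox{ vertically}.$$
Hence for $i=2,3$,
$$d\begin{pmatrix}F_1^i\\F_2^i\\F_3^i\end{pmatrix}=-4\pi\rho\begin{pmatrix}m_i+\frac12&-\frac12&0\\-\frac12&1&-\frac12\\0&-\frac12&m_i+\frac12\end{pmatrix}d\begin{pmatrix}\xi_1^i\\\xi_2^i\\\xi_3^i\end{pmatrix}.$$
The vector $(1,0,-1)$ is an eigenvector of this matrix, with eigenvalue $m_i+\frac12$. The plane orthogonal to it is invariant, and the determinant on this plane is $m_i\neq0$. Finally $m_2+\frac12>0$ and $m_3+\frac12=\frac{7r-3}{6r-2}$.\cqfd

\subsection{Solving all equations}
\begin{proposition}
\label{proposition:branches}
For small $t>0$, the Balancing Problem has the following two families of solutions, in both of which $\y'$ is a $C^4$ function of $(x,r,\tau)$:
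\begin{enumerate}
\item the $\sigma$-invariant solutions, with $x=0$ and $(r,\tau)$ arbitrary near $(3/7,1)$;
\item a curve with $\tau=1$ and $r=r_t(x)$, for $x$ near $0$, where $r_t$ is an even $C^3$ function and $r_t(0)\to3/7$ as $t\to0$.
\end{enumerate}
The solutions of (2) for $x$ and $-x$ are exchanged by $\sigma$. Moreover, at the solutions of (1) with $\tau=1$ and $r\neq r_t(0)$, the differential of $(\mathcal E,B)$ with respect to $(\y',x)$ is invertible.
\end{proposition}
Proof: by Proposition \ref{proposition:linear} and the Implicit Function Theorem, the equation $\mathcal E=0$ determines $\y'$ as a regular family of functions of $(x,r,\tau)$. Substituting, we obtain a regular family $B_t(x,r,\tau)$.

On $G_0$-invariant data, $\sigma$ acts as the reflection in the plane which bisects $[o_0,o_1]$. This reflection exchanges spheres $1$ and $3$. It preserves $r$, $\tau$ and the system $\mathcal E=0$, and changes the signs of $x$ and $B$. By uniqueness, $\y'$ is equivariant and $B_t$ is odd in $x$. This gives the first family.

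Write $B_t=x\widetilde B_t$. The function $\widetilde B_t$ is $C^3$, even in $x$, and converges in $C^2$ to $\widetilde B_0$. By Proposition \ref{proposition:linear},
$$\widetilde B_0(0,r,1)=\frac{7r-3}{6r-2},$$
which has a simple zero at $r=3/7$. So for small $t$, we have $\partial_r\widetilde B_t>0$ on a fixed neighborhood of $(0,3/7,1)$, and $\widetilde B_t(x,r,1)=0$ has a unique solution $r=r_t(x)$, which is even. The last statement holds because $\partial_xB_t(0,r,1)=\widetilde B_t(0,r,1)\neq0$ for $r\neq r_t(0)$.\cqfd

\section{Geometry of the immersion}
Let $M'_{t,x}$ be the CMC-1 surface given by Proposition \ref{proposition:glue} for the second family of solutions. We take $t$ small and $|x|<\epsilon(t)\leq t$, and decrease $\epsilon(t)$ when needed. This surface is $G_0$-invariant, depends $C^1$ on $x$, and $\sigma(M'_{t,x})=M'_{t,-x}$. It converges to $M_0$ on compact sets as $t\to0$. It consists of $n$ cylinders joined by $2n$ tubes, so it is connected and has genus $2n-n+1=n+1$ and $2n$ ends.

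\subsection{Delaunay ends}
The upper end of the first cylinder converges exponentially to the unduloid parametrized by $o_0+\exp(K)X_r$. We call it the first end.
\begin{proposition}
\label{proposition:axis}
The axis of the first end lies in a plane containing the $x_3$-axis. Along this end, the distance from its axis to the $x_3$-axis increases.
\end{proposition}
Proof: let $o$ be a point on the axis and $d$ its direction. The group $G_0$ acts transitively on the ends and preserves the Killing field $X\mapsto e_3\times X$. So the quantity $\langle o\times d,e_3\rangle=\langle e_3\times o,d\rangle$ is the same for all ends. The total torque is zero, so by \eqref{eq:ends} this quantity vanishes. This is the first statement.

The total flux leaving the first cylinder through its two ends and four necks is zero. The two ends contribute $4\pi r(1-r)d^h$, where $d^h$ is the horizontal part of $d$. Each neck contributes $4\pi\rho t+o(t)$ times a vector close to the unit vector from $o_0$ to $o_1$ or $o_{n-1}$. Hence
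$$r(1-r)\,d^h=4\rho\,t\sin(\pi/n)\,e_1+o(t).$$
Since $o$ can be chosen close to $o_0$, the second statement follows.\cqfd
\medskip

Let $\vartheta_t(x)$ be the small angle from the plane $x_2=0$ to the plane of Proposition \ref{proposition:axis}. It is the polar angle of the point where the axis meets the plane $x_3=0$, so it is a smooth function of $(a,K)$ which vanishes when $K=0$. It is odd in $x$. We define $M_{t,x}$ as the image of $M'_{t,x}$ by the rotation of angle $-\vartheta_t(x)$ about the $x_3$-axis. Points (1) and (2) of Theorem \ref{theorem:main} hold for this family.

The axis of the first end of $M_{t,x}$ lies in the plane $x_2=0$, so its asymptotic unduloid is invariant by $\sigma$. As $\sigma(M_{t,x})=M_{t,-x}$, this unduloid is the same for $x$ and $-x$. By $G_0$-invariance, the same holds for all ends.

\subsection{Embeddedness}
\begin{proposition}
For $t$ small enough, $M_{t,x}$ is properly embedded.
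\end{proposition}
Proof: remove from each neck the part where $|z|<1/4$ and $|w|<1/4$. In the slab $|x_3|\leq5\ell$, what remains is $C^1$-close to $M_0$ minus two small disks at each node, which is embedded by Lemma \ref{lemma:configuration}. A removed part lies in the ball of radius $2\rho$ about its node, above $\D_{\rho/3}$. The only points of the surface in this region belong to the same neck, which is embedded by Proposition \ref{proposition:node}.

Each end is a uniformly small normal graph over half an unduloid, so it is properly embedded and stays within distance $1$ of its axis. Divide $\R^3$ into $n$ wedges of angle $2\pi/n$ about the $x_3$-axis, bisected by the vertices $o_j$. By Proposition \ref{proposition:axis}, the axis of an end lies in the middle plane of a wedge, at distance at least $\cv a/2-o(1)>3$ from its walls. So ends in different wedges are disjoint. The two ends in the same wedge are separated by the plane $x_3=0$.\cqfd

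\subsection{The Jacobi field}
Let $\psi_t$ be the normal component of $\frac\partial{\partial x}M_{t,x}$ at $x=0$. It does not depend on the local parametrizations used to compute it, and $J\psi_t=0$.
\begin{proposition}
For $t$ small enough, $\psi_t$ decays exponentially and is not identically zero.
\end{proposition}
Proof: the first end of $M_{t,x}$ is parametrized by $m_x(X_r+u_xN_r)$ with $r=r_t(x)$, where the rigid motion $m_x$ and the function $u_x\in C^{20,1/2}_\delta$ depend $C^1$ on $x$. The unduloid parametrized by $m_xX_{r_t(x)}$ is the same for $x$ and $-x$, and $r_t'(0)=0$. So the Killing field generated by $m_x$ at $x=0$ is tangent to this unduloid. It is therefore a rotation about its axis, and is bounded on it. The variation of the end is the sum of this bounded tangent field and of a term $O(e^{-\delta s})$. The normal of the end differs from that of the unduloid by $O(e^{-\delta s})$. Hence $\psi_t=O(e^{-\delta s})$, and the other ends follow by symmetry.

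Now let $t\to0$. The family $Z_t$ converges to $0$ in $C^1$, so the derivatives of $u_S$, $K$ and $\vartheta_t$ with respect to $x$ at $x=0$ tend to $0$. By Proposition \ref{proposition:linear} the derivative of $\y'$ tends to $0$, so that of $c_1$ tends to $e_3$. On the first sphere of the chain, away from the nodes, $\psi_t$ thus converges to $\langle e_3,N\rangle$, which is not zero.\cqfd
\medskip

This proves Point (4) of Theorem \ref{theorem:main}. Since $\psi_t\neq0$, we have $M_{t,x}\neq M_{t,-x}$ for small $x\neq0$, which completes Point (3).

\subsection{The moduli space is singular}
Fix $t$. Let $M(r,\tau)$ be the $G$-invariant surfaces given by the first family of Proposition \ref{proposition:branches}, so $M_{t,0}=M(r_t(0),1)$. As $G_0$ acts freely on the ends, the chart of Section \ref{section:moduli} at $M_{t,0}$ can be chosen so that $G_0$ acts linearly. Let $\mathcal M'\subset\mathcal M$ be the set of fixed points.
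\begin{lemma}
\label{lemma:dimension}
For $r\neq r_t(0)$ close to $r_t(0)$, $\mathcal M'$ is a manifold of dimension $3$ near $M(r,1)$.
\end{lemma}
Proof: let $h$ be a smooth $G_0$-invariant function with compact support in the unduloids, outside the balls about the nodes. Add $\varepsilon h$ to the right side of \eqref{eq:MC}. By the last statement of Proposition \ref{proposition:branches}, both \eqref{eq:MC} and the Balancing Problem can be solved for small $\varepsilon$, with $r$ and $\tau=1$ fixed. The proof of Proposition \ref{proposition:glue} gives a deformation of $M(r,1)$ with mean curvature $1+\varepsilon h$. Its normal variation $v$ grows at most linearly and satisfies $Jv=2h$.

By Green's formula, every $L^2$ Jacobi field is orthogonal to all such $h$. If it is $G_0$-invariant, it vanishes on an open set, hence everywhere by unique continuation. So the differential of the mean curvature, restricted to $G_0$-invariant deformations, is onto. Its kernel is isomorphic to the invariant part of a $G_0$-invariant Lagrangian subspace of $W$, which is Lagrangian in the invariant part of $W$. The latter has dimension $6$ because $G_0$ acts simply transitively on the ends.\cqfd
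\medskip

Assume by contradiction that $\mathcal M$ is a $C^1$ submanifold near $M_{t,0}$. Then so is $\mathcal M'$, being the fixed point set of a finite group, and it has dimension $3$ by Lemma \ref{lemma:dimension}. Map $(r,\tau,\vartheta)$ to the image of $M(r,\tau)$ by the rotation of angle $\vartheta$ about the $x_3$-axis. This is a continuous map from a neighborhood of $(r_t(0),1,0)$ to $\mathcal M'$, and it is injective. Indeed, $r$ is the neck radius of the ends and $\vartheta$ is the polar angle of the axis of the first end. The norm of the flux through a given neck, divided by $t$, is $C^1$-close to $4\pi\rho\tau$, so it determines $\tau$.

By invariance of domain, the image of this map contains $M_{t,x}$ for small $x$. The axis of the first end of $M_{t,x}$ lies in the plane $x_2=0$, so $\vartheta=0$ and $M_{t,x}$ is invariant by $\sigma$. For $x\neq0$ this contradicts Points (2) and (3). Point (5) follows, and Theorem \ref{theorem:main} is proved.\cqfd

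\appendix
\section{Solutions through a neck}
The result below plays the role of the theorem on principal solutions in Appendix B of \cite{traizet}. Let $\Lambda$ be the operator which multiplies $e^{ik\theta}$ by $|k|$, and let $\langle\cdot\rangle$ denote the mean in $\theta$. For maps $f:A_t\to\R^3$ such that $s\mapsto\nabla f(s,\cdot)$ is continuous with values in $H^2(\S^1)$, define
$$\|f\|=t^{-1}|\langle f\rangle(0)|+\sup_{|s|\leq L}e^{L-|s|}\,\|\nabla f(s,\cdot)\|_{H^2}.$$
Integrating in $s$, we have $\|f(s,\cdot)\|_{H^3}\leq Ce^{|s|-L}\|f\|$. On the disk $|z|\leq1$, that is $s\leq L$, we consider maps vanishing at $z=0$, with the norm $\sup e^{L-s}\|\nabla f(s,\cdot)\|_{H^2}$. The disk $|w|\leq1$ is treated symmetrically. Given $b\in\R^3$ and $\phi^\pm\in H^3(\S^1,\R^3)$ with mean zero, let
$$h^\pm=e^{(\pm s-L)\Lambda}\phi^\pm,\qquad h=tbs+h^++h^-.$$
So $h^+$ and $h^-$ are the harmonic extensions of $\phi^+$ and $\phi^-$ to the disks $|z|\leq1$ and $|w|\leq1$.
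\begin{theorem}
\label{theorem:neck}
Fix a large ball in the space of data $(b,\phi^+,\phi^-)$. For $\rho\geq0$ and $t>0$ small enough, there are solutions of \eqref{eq:H}, denoted $f$ on $A_t$ and $f^\pm$ on the two disks, with the following properties. All constants are independent of $t$.
\begin{enumerate}
\item $\|f-h\|\leq C\rho$, $\|f^\pm-h^\pm\|\leq C\rho$ and $\langle f_s\rangle(0)=tb$. These solutions depend smoothly on $\rho$ and the data, with bounded derivatives of each order. The map $f^\pm$ only depends on $(\rho,\phi^\pm)$ and is smooth at the center of the disk.
\item Every smooth solution on the closed disk which vanishes at $0$ and is $C^4$-close to a linear isometry is equal to $f^\pm$ for some $\phi^\pm$.
\item $\|f-(tbs+f^++f^-)\|\leq Ct|\log t|$.
\item The restriction of $f$ to $1/4\leq|z|\leq3/4$, extended at $t=0$ by that of $f^+$, is a regular family of functions of the data in any $C^k$ norm. The same holds for $w$ and $f^-$.
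\end{enumerate}
\end{theorem}
Proof: a right inverse of the Laplacian on $A_t$ is
$$\mathcal GQ(s)=-\frac12\int_{-L}^L\Lambda^{-1}e^{-|s-s'|\Lambda}\big(Q-\langle Q\rangle\big)(s')\,ds'+\int_0^s\!\!\int_0^{s'}\langle Q\rangle(s'')\,ds''\,ds'.$$
On functions with mean zero, the norm of $e^{-|s-s'|\Lambda}$ is $e^{-|s-s'|}$. Since $e^{L-|s|}e^{-|s-s'|}\leq e^{L-|s'|}$, we obtain
\begin{equation}
\label{eq:green}
\|\mathcal GQ\|\leq C\int_{-L}^Le^{L-|s|}\,\|Q(s,\cdot)\|_{H^2}\,ds.
\end{equation}
On the disk $s\leq L$, define $\mathcal G^+$ by the same formula with all lower limits replaced by $-\infty$. It satisfies the same estimate with the weight $e^{L-s}$. Define $\mathcal G^-$ symmetrically.
\begin{enumerate}
\item Let $Q(f)=2f_s\times f_\theta$. As $H^2(\S^1)$ is an algebra, $\|Q(f)(s,\cdot)\|_{H^2}\leq Ce^{2(|s|-L)}\|f\|^2$. By \eqref{eq:green}, $\mathcal GQ$ is a quadratic map whose norm is bounded independently of $t$. Also $\|h\|$ is bounded. So for small $\rho$, the equations
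$$f=h+\rho\,\mathcal GQ(f),\qquad f^\pm=h^\pm+\rho\,\mathcal G^\pm Q(f^\pm)$$
are solved by a uniform contraction on a fixed ball, and the solutions have the stated dependence. The maps $f^\pm$ are Lipschitz on the disk and have bounded Laplacian, so they are smooth in its interior by elliptic regularity, with uniform bounds.
\item If $f^+$ is such a solution, $f^+-\rho\,\mathcal G^+Q(f^+)$ is harmonic and $O(|z|)$. So it is equal to $h^+$ for some $\phi^+$ with mean zero, and we conclude by uniqueness of the fixed point.
\item Let $\widetilde f=tbs+f^++f^-$. Then
$$\widetilde f-h-\rho\,\mathcal GQ(\widetilde f)=\rho\sum_\pm(\mathcal G^\pm-\mathcal G)Q(f^\pm)-\rho\,\mathcal G\big(Q(\widetilde f)-Q(f^+)-Q(f^-)\big).$$
We have $\|\nabla f^\pm(s,\cdot)\|_{H^2}\leq Ce^{\pm s-L}$, so the cross terms in the last bracket are bounded by $C(t^2+te^{|s|-L})\leq Cte^{|s|-L}$. By \eqref{eq:green}, they contribute at most $CtL$. Next, $Q(f^+)=O(e^{2(s-L)})$. So the non-constant modes of $(\mathcal G^+-\mathcal G)Q(f^+)$, which come from $s'<-L$, have a gradient $O(t^4)$. Its mean is an affine function of $s$ whose value and slope at $0$ are $O(t^2)$. Its norm is therefore $O(t)$, and likewise for $f^-$. Thus $\widetilde f$ solves the fixed point equation up to an error of norm $O(tL)$, and $\|f-\widetilde f\|\leq CtL$ by contraction.
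\item On a slightly larger annulus, $f$ and $f^+$ are bounded in $C^1$, so they are bounded in $C^k$ on the given annulus. Their difference, and their derivatives with respect to the data, solve linear elliptic equations with bounded coefficients. The result follows from Points (1) and (3) and interior estimates.\cqfd
\end{enumerate}

\begin{thebibliography}{99}
\bibitem{cr}
M. Crandall, P. Rabinowitz:
{\em Bifurcation from simple eigenvalues.}
J. Funct. Anal. 8 (1971), 321--340.
\bibitem{gkkrs}
K. Gro\ss e-Brauckmann, N. Korevaar, R. Kusner, J. Ratzkin, J. Sullivan:
{\em Coplanar $k$-unduloids are nondegenerate.}
Int. Math. Res. Not. (2009), no. 18, 3391--3416.
\bibitem{kapouleas}
N. Kapouleas:
{\em Complete constant mean curvature surfaces in euclidean three-space.}
Annals of Mathematics 131 (1990), 239--330.
\bibitem{kkr}
N. Korevaar, R. Kusner, J. Ratzkin:
{\em On the nondegeneracy of constant mean curvature surfaces.}
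Geom. Funct. Anal. 16 (2006), 891--923.
\bibitem{kks}
N. Korevaar, R. Kusner, B. Solomon:
{\em The structure of complete embedded surfaces with constant mean curvature.}
J. Diff. Geom. 30 (1989), 465--503.
\bibitem{kmp}
R. Kusner, R. Mazzeo, D. Pollack:
{\em The moduli space of complete embedded constant mean curvature surfaces.}
Geom. Funct. Anal. 6 (1996), 120--137.
\bibitem{mp}
R. Mazzeo, F. Pacard:
{\em Constant mean curvature surfaces with Delaunay ends.}
Comm. Anal. Geom. 9 (2001), 169--237.
\bibitem{nodoids}
R. Mazzeo, F. Pacard:
{\em Bifurcating nodoids.}
Contemp. Math. 314 (2002), 169--186.
\bibitem{mpp}
R. Mazzeo, F. Pacard, D. Pollack:
{\em Connected sums of constant mean curvature surfaces in Euclidean 3 space.}
J. reine angew. Math. 536 (2001), 115--165.
\bibitem{nosym}
M. Traizet:
{\em An embedded minimal surface with no symmetries.}
J. Diff. Geom. 60 (2002), 103--153.
\bibitem{traizet}
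M. Traizet:
{\em Opening nodes in the DPW method: co-planar case.}
arXiv:2008.07461 (2020).
\bibitem{yin}
H. Yin:
{\em Higher order neck analysis of harmonic maps and its applications.}
arXiv:1904.07354 (2019).
\end{thebibliography}
\end{document}
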